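\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\z}{\mathbb Z}
\newcommand{\q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\spc}{\text{spin}^c}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\st}{\,:\,}
\newcommand{\proof}{{\em Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Finiteness of definite intersection forms\\with a given boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
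We prove that, up to diagonal summands, only finitely many definite lattices
occur as intersection forms of smooth $4$--manifolds with a given boundary.
If the boundary is a rational homology sphere then the rank of the
non-diagonal part is at most quadratic in Fr\o yshov's $h$--invariant.
The main step is a positive answer to Elkies' question about unimodular
lattices with long shadows.
\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Donaldson \cite{Donaldson}, a definite intersection form of a
smooth closed $4$--manifold is diagonal over the integers. This fails as soon
as a boundary is allowed, and one would like to know how badly it can fail
when the boundary $Y$ is prescribed. The standard tool is the invariant $h(Y)$
which Fr\o yshov \cite{Fr10}, building on \cite{Fr96}, extracted from the
monopole Floer cohomology of a $\spc$ rational homology $3$--sphere, or its
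Heegaard Floer counterpart \cite{OS}. For a definite $4$--manifold bounded by
$Y$, this invariant limits the amount by which the square of a characteristic
vector can fall short of the rank. If the form is even, this is a bound on the
rank itself. If the form is odd, it is not obvious that infinitely many
non-diagonal forms are excluded. Elkies \cite{Elkies2} raised the underlying
question about lattices in 1995, and to our knowledge it has been answered only
for the first few values of the bound.

In this paper we answer the question in general. As a consequence,
Donaldson's theorem holds for every boundary with finitely many exceptions.
Here one has to disregard diagonal summands, since these can always be created
by blowing up.

Our approach is to measure a lattice by a second invariant, which comes from
instanton rather than monopole theory. In \cite{Fr04} Fr\o yshov considered
certain signed sums over the shortest vectors in a residue class modulo $2$.
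We attach to each class a number, its {\em defect}, which records how early
these sums become non-zero. A product of three theta series shows that all
defects are bounded in terms of the shortest characteristic vector. On the
other hand, in a lattice without vectors of square one, a class containing no
short vector forces some defect to be large. The proof of this second fact
locates a binary code among the shortest vectors of the class and applies an
averaging argument from coding theory to it.

Gauge theory enters only through two known inequalities, which are quoted in
Section~\ref{sec:forms}. The bounds we obtain are quadratic, whereas the known
examples grow linearly. We do not know whether a linear bound holds.

\section{Main results}

\subsection{Definite $4$--manifolds}

In this paper a {\em lattice} is a finitely generated free Abelian group $L$
with a positive definite, symmetric, integer valued bilinear form $x\cdot y$.
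We write $x^2=x\cdot x$. The vectors of square one span an orthogonal summand
of $L$, so that
\[L=\z^N\oplus\hat L,\]
where $\z^N$ has the standard form and $\hat L$ has no vector of square one.
We call $\hat L$ the {\em reduced part} of $L$, and say $L$ is {\em reduced}
if $N=0$.

All manifolds will be smooth, compact, connected and oriented. If $W$ is a
$4$--manifold with $b^+(W)=0$, let $L_W$ be the quotient of $H_2(W;\z)$ by the
radical of the intersection form, equipped with the negative of that form.
This is a lattice of rank $b^-(W)$.

\begin{thm}\label{thm:finite}
Let $Y$ be a closed $3$--manifold. As $W$ runs through all $4$--manifolds with
$\partial W=Y$ and $b^+(W)=0$, the lattices $\hat L_W$ fall into finitely many
isomorphism classes.
\end{thm}

The corresponding statement for $b^-(W)=0$ follows by reversing orientations.
Smoothness is essential, since by Freedman's work \cite{Freedman} every
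unimodular form is realized by a topological $4$--manifold bounded by any given
integral homology sphere.

Choe and Park \cite{Choe-Park} proved the conclusion of
Theorem~\ref{thm:finite} for rational homology spheres which also bound a
positive definite $4$--manifold, and for spherical space forms. For even forms
it follows directly from the inequalities of \cite{Fr96,OS,Behrens-Golla}.
For some particular surgeries on knots of small genus, complete lists of
lattices were found by Scaduto \cite{Scaduto} and Golla--Scaduto
\cite{Golla-Scaduto}.

For rational homology spheres we have an explicit version. Let $h$ denote any
one of the invariants $h_p$ of \cite{Fr10}, with the sign convention of that
paper. Thus $h=-1$ for the boundary of the negative definite $E_8$--manifold.

\begin{thm}\label{thm:rank}
Let $W$ be a negative definite $4$--manifold whose boundary $Y$ is a rational
homology sphere.
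\begin{description}
\item[(i)]If $Y$ is an integral homology sphere then
\[\rk\hat L_W\le48\,h(Y)^2+16\,|h(Y)|.\]
\item[(ii)]In general, let $H$ be the maximum of $-h(Y,\ft)$ over all $\spc$
structures $\ft$ on $Y$. Then
\[\rk\hat L_W\le1536\,H^2+80\,H.\]
\end{description}
\end{thm}

Note that the order of $H_1(Y;\z)$ does not appear in (ii). We record two
consequences of Theorem~\ref{thm:finite}.

\begin{cor}\label{cor:homeo}
For every integral homology $3$--sphere $Y$ there is a finite set of
$4$--manifolds such that each simply connected, negative definite
$4$--manifold bounded by $Y$ is homeomorphic to the connected sum of a member
of this set and some copies of $\overline{\mathbb{CP}}{}^2$.
\end{cor}

\begin{cor}\label{cor:genus}
Fix integers $g\ge0$ and $k\ge1$. Consider all pairs
$(H_2(X;\z)/\text{torsion},[\Sigma])$, where $X$ is a closed $4$--manifold with
$b^+(X)=1$ and $\Sigma\subset X$ is an embedded surface of genus $g$ and
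self-intersection $k$. Up to isometry and the addition of summands
$\langle-1\rangle$ orthogonal to $[\Sigma]$, there are only finitely many such
pairs.
\end{cor}

\subsection{Lattices with long shadows}

Let $L$ be a lattice of rank $n$ and $L^*\subset L\otimes\q$ its dual. Set
\[\Char(L):=\{\xi\in L^*\st\xi\cdot x\equiv x^2\bmod2\ \text{ for all }x\in L\}.\]
This is a coset of $2L^*$, and $\frac12\Char(L)$ is known as the {\em shadow}
of $L$. We define
\[\del(L):=\frac18\Big(n-\min_{\xi\in\Char(L)}\xi^2\Big).\]
The function $\del$ is additive under orthogonal sums and vanishes on $\z$.
Hence $\del(L)=\del(\hat L)$.

\begin{thm}\label{thm:lattice}
Let $L$ be a reduced lattice of rank $n$ and set $\del=\del(L)$. Then
$\del\ge0$, and the following hold:
\begin{description}
\item[(i)]If $L$ is unimodular then $n\le48\,\del^2+16\,\del$.
\item[(ii)]In general, $n\le1536\,\del^2+80\,\del$.
\end{description}
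\end{thm}

The case $\del=0$ of (i) is Elkies' characterization of $\z^n$
\cite{Elkies1}, which Owens and Strle \cite{Owens-Strle} extended to lattices
of arbitrary determinant. In \cite{Elkies2} Elkies classified the reduced
unimodular lattices with $\del=1$. The largest one is the shorter Leech lattice
$O_{23}$. He then asked whether for every $k$ there is a bound $N_k$ on the
rank of a reduced unimodular lattice with $\del\le k$.

Gaulter \cite{Gaulter1} showed that $N_2\le2907$ and $N_3\le8388630$, and
lowered the first number in \cite{Gaulter2}. Nebe and Venkov
\cite{Nebe-Venkov} obtained the sharp bound $46$ for lattices with $\del=2$ and
no vectors of square one or two. We are not aware of any earlier bound for
$k\ge4$. By Theorem~\ref{thm:lattice} and the example of the $k$--fold sum of
$O_{23}$, the best possible $N_k$ satisfies
\[23k\le N_k\le48k^2+16k.\]
For instance, $N_3\le480$. As explained in \cite{Elkies2}, this also answers the
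parallel question for binary self-dual codes.

\subsection{The defect of an extremal vector}
\label{subsec:defect}

A vector $v$ in a lattice $L$ is called {\em extremal} if no element of $v+2L$
is shorter than $v$. Since $(v-2x)^2=v^2+4(x^2-x\cdot v)$, this means that
\begin{equation}\label{eqn:extremal}
x\cdot v\le x^2\quad\text{for all $x\in L$.}
\end{equation}
The shortest elements of $v+2L$ are then the vectors $v-2x$, where $x$ runs
through the finite set
\[D(v):=\{x\in L\st x\cdot v=x^2\}.\]
For any polynomial function $f$ on $L\otimes\R$ set
\[S_v(f):=\sum_{x\in D(v)}(-1)^{x^2}f(x).\]

\begin{defn}
Let $m(v)$ be the smallest degree of a polynomial $f$ with $S_v(f)\neq0$. The
{\em defect} of $v$ is the integer
\[e(v):=v^2-m(v).\]
The largest defect of an extremal vector in $L$ is denoted $e(L)$.
\end{defn}

We will see in Section~\ref{sec:extremal} that $m(v)$ exists and that
$e(v)\ge0$. Up to normalization, the sums $S_v$ and the invariant $e(L)$ are
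those of Fr\o yshov \cite{Fr04}, who used them to estimate the instanton
$h$--invariant. They were studied further in \cite{Scaduto}. We will not need
their gauge theoretic meaning. Theorem~\ref{thm:lattice} will be deduced from
the following two results.

\begin{thm}\label{thm:upper}
For every unimodular lattice $L$ one has $e(L)\le4\,\del(L)$.
\end{thm}

\begin{thm}\label{thm:lower}
Let $L$ be a reduced lattice and set $r=e(L)$. Then every extremal vector
$v\in L$ satisfies
\[v^2\le3r^2+2r.\]
\end{thm}

The assumption in Theorem~\ref{thm:lower} cannot be dropped. In $\z^n$ the set
$D(v)$ consists of the vertices of a cube of dimension $v^2$, and all defects
are zero.

\subsection{Outline}

Section~\ref{sec:extremal} collects some elementary facts about extremal
vectors. Section~\ref{sec:theta} proves Theorem~\ref{thm:upper} by means of
theta series with harmonic coefficients. Section~\ref{sec:codes}, which is
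independent of it and contains the main idea, proves Theorem~\ref{thm:lower}.
In Section~\ref{sec:lattice} the two results are combined, and lattices of
arbitrary determinant are reduced to unimodular ones. The applications to
$4$--manifolds are given in Section~\ref{sec:forms}.

\section{Extremal vectors}
\label{sec:extremal}

Throughout this section $v$ will be an extremal vector in a lattice $L$. An
element $x\in L$ belongs to $D(v)$ precisely when it is orthogonal to $v-x$.
Therefore $D(v)$ contains $0$ and $v$ and is preserved by the involution
$x\mapsto v-x$. For every non-zero $x\in D(v)$ the integer $x\cdot v=x^2$ lies
between $1$ and $v^2$. Thus the polynomial
\[f(x)=\prod_{a=1}^{v^2}(a-x\cdot v)\]
vanishes at all points of $D(v)$ except $0$, and $S_v(f)\neq0$. This shows that
$m(v)$ is defined and at most $v^2$. Since $L$ has only finitely many extremal
vectors, $e(L)$ is a non-negative integer.

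By a {\em decomposition} of $v$ we mean an expression
\[v=u_1+\dots+u_\ell\]
in which the $u_i$ are mutually orthogonal, non-zero elements of $L$.

\begin{lemma}\label{lemma:basic}
Let $v=u_1+\dots+u_\ell$ be a decomposition. Then
\begin{equation}\label{eqn:basic}
\sum_{i=1}^\ell|x\cdot u_i|\le x^2\quad\text{for all $x\in L$.}
\end{equation}
Moreover, the following hold:
\begin{description}
\item[(i)]If $x\in D(v)$ then $0\le x\cdot u_i\le u_i^2$ for all $i$.
\item[(ii)]Each $u_i$ is extremal. If $x\in D(u_i)$ then $x\cdot u_j=0$ for
$j\neq i$, and $x\in D(v)$.
\end{description}
\end{lemma}

\proof For any choice of signs, the vector $\sum_i\pm u_i$ lies in $v+2L$ and
has the same length as $v$, so it is extremal. Applying \eqref{eqn:extremal}
with the signs of the numbers $x\cdot u_i$ gives \eqref{eqn:basic}.

If $x\in D(v)$ then $\sum_ix\cdot u_i=x^2$. By \eqref{eqn:basic} no term of
this sum can be negative. The same is true with $v-x$ in place of $x$, which
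proves (i).

By \eqref{eqn:basic} we have $x\cdot u_i\le x^2$ for all $x\in L$, so $u_i$ is
extremal. If equality holds then all other terms in \eqref{eqn:basic} vanish,
and $x\cdot v=x^2$. This proves (ii).\qed

If $g\in D(v)$ is different from $0$ and $v$, then $v=g+(v-g)$ is a
decomposition. Hence:

\begin{cor}\label{cor:face}
Every $g\in D(v)$ is extremal and satisfies $D(g)\subset D(v)$.
\end{cor}

\begin{lemma}\label{lemma:atoms}
If $v\neq0$ then $v$ has a decomposition in which $u_i^2\le e(L)+1$ for all
$i$.
\end{lemma}

\proof The number of terms in a decomposition is at most the rank of $L$.
Choose one with as many terms as possible. Suppose $D(u_i)$ contained an
element $x$ different from $0$ and $u_i$. Then $x$ and $u_i-x$ would be
orthogonal to each other and, by Lemma~\ref{lemma:basic}~(ii), to all $u_j$
with $j\neq i$. This would give a decomposition with more terms. Therefore
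$D(u_i)=\{0,u_i\}$.

The polynomial $f(x)=u_i^2-x\cdot u_i$ has degree one and vanishes at $u_i$ but
not at $0$. Hence $m(u_i)\le1$, and $u_i^2\le e(u_i)+1$.\qed

\section{Theta series}
\label{sec:theta}

In this section $L$ is a unimodular lattice of rank $n\ge1$. Let $P$ be a
homogeneous harmonic polynomial of degree $d$ on $L\otimes\R$, and set
$k=\frac n2+d$. For $a,b\in L$ and $\tau$ in the upper half-plane we define
\[\theta_{a,b}(\tau):=\sum_{y\in L+a/2}P(y)\,e^{\pi i\tau y^2+\pi i\,y\cdot b}.\]
These are holomorphic functions of $\tau$. Fix a shortest element $w$ of
$\Char(L)\subset L$, so that
\[w^2=n-8\,\del(L).\]

\begin{lemma}\label{lemma:transf}
For all $a,b\in L$ the following hold:
\begin{description}
\item[(i)]$|\theta_{a,b}(\tau+1)|=|\theta_{a,c}(\tau)|$ for any $c\in L$ with
$c\equiv a+b+w\bmod2L$.
\item[(ii)]$|\theta_{a,b}(-1/\tau)|=|\tau|^k\,|\theta_{b,a}(\tau)|$.
\end{description}
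\end{lemma}

\proof Write $y=x+a/2$ with $x\in L$. Up to factors of modulus one which do not
depend on $x$, the number $e^{\pi iy^2+\pi i\,y\cdot b}$ equals
$(-1)^{x^2+x\cdot a+x\cdot b}$, and $e^{\pi i\,y\cdot c}$ equals
$(-1)^{x\cdot c}$. These signs agree, because $x^2\equiv x\cdot w\bmod2$. This
proves (i).

For (ii) we use Hecke's identity (see \cite[Theorem~IV.3.4]{Stein-Weiss}),
according to which the Fourier transform of
$\phi(y)=P(y)e^{\pi i\tau y^2}$ is
\[\hat\phi(y)=(\tau/i)^{-n/2}\,\tau^{-d}\,P(y)\,e^{-\pi iy^2/\tau}.\]
Since $L=L^*$, Poisson summation gives
\[\sum_{y\in L+a/2}\phi(y)\,e^{\pi i\,y\cdot b}
=e^{\pi i\,a\cdot b/2}\sum_{y\in L-b/2}\hat\phi(y)\,e^{\pi i\,y\cdot a}.\]
Now $L-b/2=L+b/2$, so
$|\theta_{a,b}(\tau)|=|\tau|^{-k}|\theta_{b,a}(-1/\tau)|$. Exchanging $a$ and
$b$ we obtain (ii).\qed

\begin{prop}\label{prop:valence}
Let $v\in L$ be extremal. If $\theta_{v,v}$ is not identically zero then
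\[v^2-d\le4\,\del(L).\]
\end{prop}

\proof Consider the three functions $\theta_{v,v}$, $\theta_{v,w}$,
$\theta_{w,v}$. By Lemma~\ref{lemma:transf}, as far as absolute values are
concerned, the substitution $\tau\mapsto\tau+1$ exchanges the first two and
preserves the third. Apart from the factor $|\tau|^k$, the substitution
$\tau\mapsto-1/\tau$ preserves the first and exchanges the last two. In
particular, none of the three functions is identically zero.

Let $\eta$ be the Dedekind eta function. It has no zeros, and
$|\eta(\tau)|^2(\Imag\tau)^{1/2}$ is invariant under $\text{SL}_2(\z)$.
Therefore
\[F:=\frac{\theta_{v,v}\,\theta_{v,w}\,\theta_{w,v}}{\eta^{6k}}\]
is a non-zero holomorphic function on the upper half-plane whose absolute value
is invariant under $\text{SL}_2(\z)$. (Note that $6k$ is an integer.)

Set $t=\Imag\tau$. The shortest vectors in $L+v/2$ and $L+w/2$ have squares
$v^2/4$ and $w^2/4$, respectively, and $|\eta(\tau)|\,e^{\pi t/12}\to1$ as
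$t\to\infty$. Hence, for $t\ge1$,
\[|F(\tau)|\le Ce^{-\pi\nu t},\qquad
\nu:=\frac{v^2}2+\frac{w^2}4-\frac k2=\frac12\big(v^2-d-4\,\del(L)\big),\]
where $C$ is a constant. If $\nu$ were positive then $|F|$ would tend to zero
at the cusp of the standard fundamental domain, and would therefore attain its
maximum on the upper half-plane. By the maximum principle $F$ would be
constant, hence zero. This is a contradiction, so $\nu\le0$.\qed

{\em Proof of Theorem~\ref{thm:upper}:} We may assume $n\ge1$. Let $v\in L$ be
extremal. The points $x-v/2$ with $x\in D(v)$ are exactly the shortest vectors
in $L+v/2$, and they lie on a sphere centred at the origin. On such a sphere,
any polynomial of degree $m(v)$ agrees with a sum of homogeneous harmonic
polynomials of degree at most $m(v)$. We can therefore find a homogeneous
harmonic polynomial $P$ of degree $d\le m(v)$ such that
\begin{equation}\label{eqn:leading}
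\sum_{x\in D(v)}(-1)^{x^2}P(x-v/2)\neq0.
\end{equation}
(If $v=0$, take $P=1$.) For $x\in D(v)$ and $y=x-v/2$ one has
\[e^{\pi i\,y\cdot v}=e^{-\pi iv^2/2}\,(-1)^{x^2}.\]
Thus the sum in \eqref{eqn:leading} is, up to a non-zero factor, the
coefficient of $e^{\pi i\tau v^2/4}$ in the series $\theta_{v,v}$ formed with
$P$. Proposition~\ref{prop:valence} now yields
\[e(v)=v^2-m(v)\le v^2-d\le4\,\del(L).\]
\qed

\section{Decompositions and codes}
\label{sec:codes}

Let $v$ be an extremal vector in a lattice $L$, and fix a decomposition
\[v=u_1+\dots+u_\ell.\]
We will bound the number $\ell$ in terms of $e(L)$.

\begin{defn}
An element $g\in D(v)$ is called {\em transversal} if $g\cdot u_i\le1$ for all
$i$.
\end{defn}

The zero vector is always transversal. The idea is that, when $\ell$ is large,
either there is a long transversal vector $g$, and then $g$ has large defect,
or there is none, and then $v$ has large defect. We begin with the second
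alternative.

\begin{prop}\label{prop:count}
If $s$ is the largest square of a transversal vector then
\[\ell\le e(v)+s.\]
\end{prop}

\proof Consider the polynomial
\[f(x):=\prod_{a=1}^s(a-x\cdot v)\ \prod_{i=1}^\ell\prod_{a=2}^{u_i^2}
(a-x\cdot u_i),\]
where empty products are equal to $1$. It has degree
\[s+\sum_{i=1}^\ell(u_i^2-1)=s+v^2-\ell,\]
and $f(0)\neq0$. Let $x$ be a non-zero element of $D(v)$. If $x$ is not
transversal then by Lemma~\ref{lemma:basic}~(i) there is an $i$ with
$2\le x\cdot u_i\le u_i^2$. If $x$ is transversal then
$1\le x\cdot v=x^2\le s$. In both cases $f(x)=0$. Hence $S_v(f)=f(0)\neq0$, so
that $m(v)\le s+v^2-\ell$.\qed

Now let $g$ be a non-zero transversal vector. For the next two results we set
$s=g^2$. By Lemma~\ref{lemma:basic}~(i) each $g\cdot u_i$ is $0$ or $1$, and the
sum of these numbers is $g\cdot v=s$. After renumbering we may assume that
$g\cdot u_i=1$ for $i\le s$ and $g\cdot u_i=0$ for $i>s$.

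If $x\in D(g)$ then both $x$ and $g-x$ lie in $D(v)$, by
Corollary~\ref{cor:face}. Lemma~\ref{lemma:basic}~(i) then gives
$0\le x\cdot u_i\le g\cdot u_i$ for all $i$. We thus obtain a map
\[c:D(g)\to\{0,1\}^s,\qquad c_i(x):=x\cdot u_i,\]
which satisfies
\begin{equation}\label{eqn:weight}
\sum_{i=1}^sc_i(x)=x\cdot v=x^2.
\end{equation}

\begin{lemma}\label{lemma:isometry}
For all $x,y\in D(g)$, the Hamming distance between $c(x)$ and $c(y)$ is equal
to $(x-y)^2$.
\end{lemma}

\proof Applying \eqref{eqn:basic} to the vectors $x-y$ and $x+y-g$ we get
\begin{align*}
\sum_{i=1}^s|c_i(x)-c_i(y)|&\le(x-y)^2,\\
\sum_{i=1}^s|c_i(x)+c_i(y)-1|&\le(x+y-g)^2.
\end{align*}
For each $i$, one of the two terms on the left is $1$ and the other is $0$.
Hence the left hand sides add up to $s$. The right hand sides add up to
\[2(x^2-x\cdot g)+2(y^2-y\cdot g)+g^2=s.\]
Therefore both inequalities are equalities.\qed

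The next proposition is the only place in the proof of
Theorem~\ref{thm:lower} where we use that $L$ is reduced. The argument is a
familiar one in coding theory (cf.\ \cite{Delsarte}): if no two words of a
binary code are adjacent, then the dual distance distribution is non-negative
and has mean equal to half the length.

\begin{prop}\label{prop:code}
If $L$ is reduced then every non-zero transversal vector $g$ satisfies
\[g^2<2\,e(g).\]
\end{prop}

\proof For each subset $I\subset\{1,\dots,s\}$ set
\[A_I:=\sum_{x\in D(g)}\ \prod_{j\in I}(-1)^{c_j(x)}.\]
Let $\epsilon_{ij}$ be $1$ if $i=j$ and $0$ otherwise. Then
$s-2|I|=\sum_i\prod_{j\in I}(-1)^{\epsilon_{ij}}$, so
\begin{align*}
\sum_I(s-2|I|)\,A_I^2
&=\sum_{i=1}^s\ \sum_{x,y\in D(g)}\ \sum_I\ \prod_{j\in I}
(-1)^{c_j(x)+c_j(y)+\epsilon_{ij}}\\
&=\sum_{i=1}^s\ \sum_{x,y\in D(g)}\ \prod_{j=1}^s
\Big(1+(-1)^{c_j(x)+c_j(y)+\epsilon_{ij}}\Big).
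\end{align*}
The last product vanishes unless $c(x)$ and $c(y)$ differ in the $i$'th place
and nowhere else. By Lemma~\ref{lemma:isometry} this would imply $(x-y)^2=1$,
which is impossible because $L$ is reduced. Therefore
\[\sum_I(s-2|I|)\,A_I^2=0.\]
The term with $I=\emptyset$ is positive. Hence some other term is negative,
i.e.\ there is an $I$ with $|I|>s/2$ and $A_I\neq0$.

For this $I$ consider the polynomial
\[f(x):=\prod_{j\le s,\ j\notin I}(1-2\,x\cdot u_j),\]
which has degree $s-|I|$. For $x\in D(g)$ we have
$1-2\,x\cdot u_j=(-1)^{c_j(x)}$. Together with \eqref{eqn:weight} this gives
\[(-1)^{x^2}f(x)=\prod_{j\in I}(-1)^{c_j(x)}.\]
Thus $S_g(f)=A_I\neq0$. It follows that $m(g)\le s-|I|$, and therefore
$e(g)\ge|I|>s/2$.\qed

{\em Proof of Theorem~\ref{thm:lower}:} We may assume $v\neq0$. By
Lemma~\ref{lemma:atoms} there is a decomposition $v=u_1+\dots+u_\ell$ with
$u_i^2\le r+1$ for all $i$. Let $s$ be the largest square of a transversal
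vector. By Proposition~\ref{prop:count},
\[1\le\ell\le r+s.\]
By Proposition~\ref{prop:code}, either $s=0$ or $s\le2r-1$. In both cases
$r\ge1$ and $\ell\le3r-1$. Hence
\[v^2=\sum_{i=1}^\ell u_i^2\le(3r-1)(r+1)\le3r^2+2r.\]
\qed

\section{Proof of Theorem~\ref{thm:lattice}}
\label{sec:lattice}

We first treat the unimodular case.

\medskip
{\em Proof of Theorem~\ref{thm:lattice}~(i):} Set $r=e(L)$. By
Theorem~\ref{thm:upper} we have $0\le r\le4\del$. Since $L$ is unimodular,
$\Char(L)$ is a coset of $2L$ in $L$, so its shortest element $w$ is extremal.
Theorem~\ref{thm:lower} gives
\[n-8\del=w^2\le3r^2+2r\le48\,\del^2+8\,\del.\]
\qed

The general case requires two lemmas. The first one is due to Owens and Strle
\cite{Owens-Strle}; we include a proof for completeness. By $L^4$ we mean the
orthogonal sum of four copies of $L$.

\begin{lemma}\label{lemma:glue}
For any lattice $L$ there is a unimodular lattice $M$ containing $L^4$ with
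finite index. Any such $M$ satisfies $\del(M)\le4\,\del(L)$.
\end{lemma}

\proof Let $K$ be maximal among the (integral) lattices with
$L\subset K\subset L^*$, and let $d$ be the exponent of the finite group
$K^*/K$. We claim that $d$ is square-free. Suppose $p^2$ divides $d$ for some
prime $p$, and let $x\in K^*$ represent an element of order $d$. Then
$y=(d/p)x$ does not lie in $K$, and $y^2=(d/p^2)\,(dx)\cdot x$ is an integer.
Thus $K+\z y$ is a larger lattice, contrary to the choice of $K$.

Modulo any prime, $-1$ is a sum of two squares. We can therefore choose
integers $a,b$ such that $d$ divides $1+a^2+b^2$. Let $M$ be generated by $K^4$
and the vectors
\[(x,\,y,\,ax+by,\,bx-ay),\qquad x,y\in K^*.\]
These vectors have integral products with $K^4$. The product of two of them is
$(1+a^2+b^2)(x\cdot x'+y\cdot y')$, which is an integer because
$dK^*\subset K$. Hence $M$ is a lattice. Since $M/K^4$ is isomorphic to
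$(K^*/K)^2$, it has order $(\det K)^2$. As $\det K^4=(\det K)^4$, it follows
that $M$ is unimodular.

Finally, $\Char(M)\subset\Char(L^4)$, so
$\del(M)\le\del(L^4)=4\,\del(L)$.\qed

\begin{lemma}\label{lemma:cover}
Let $M$ be a lattice in which every extremal vector has square at most $B$.
Then every coset of $2M$ in $M\otimes\R$ contains a vector of square at most
$4B$.
\end{lemma}

\proof This is a standard halving argument. Let $\rho$ be the largest distance
from a point of $M\otimes\R$ to $M$. Every point is within distance $\rho/2$ of
$\frac12M$, and by assumption every point of $\frac12M$ is within distance
$\sqrt B/2$ of $M$. Hence $\rho\le\rho/2+\sqrt B/2$, i.e.\ $\rho\le\sqrt B$.
Every point is therefore within distance $2\sqrt B$ of $2M$.\qed

{\em Proof of Theorem~\ref{thm:lattice}~(ii):} Set $\La=L^4$, and choose $M$ as
in Lemma~\ref{lemma:glue}, so that $\La\subset M\subset\La^*$. The lattice
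$\La$ is reduced, but $M$ need not be. Write
\[M=\z^N\oplus\hat M,\]
where $N\le4n$, and let $e_1,\dots,e_N$ be an orthonormal basis of $\z^N$. By
Theorem~\ref{thm:upper},
\[0\le e(\hat M)\le4\,\del(\hat M)=4\,\del(M)\le16\,\del.\]
In particular, $\del\ge0$. By Theorem~\ref{thm:lower}, every extremal vector of
$\hat M$ has square at most
\[B:=768\,\del^2+32\,\del.\]

It remains to deal with the summand $\z^N$, which we do by averaging over the
characteristic vectors of $\La$. Fix $w\in\Char(M)$. Then $w\cdot e_i$ is odd
for all $i$. For each $\chi$ in the finite group $\La^*/M$, the coset
$w+2\chi+2M$ is contained in $\Char(\La)$. Choose
$t_i(\chi)\in[-\frac12,\frac12]$ congruent to $\chi\cdot e_i$ modulo $1$.

We minimize over the coset separately in each summand of $M$. The $i$'th
coordinate is determined modulo $2$, and the smallest absolute value it can
take is $1-2|t_i(\chi)|$. For the summand $\hat M$ we use
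Lemma~\ref{lemma:cover}. Since $0\le1-2|t|\le\cos(\pi t)$ for $|t|\le\frac12$,
we obtain
\[4(n-8\del)=\min_{\xi\in\Char(\La)}\xi^2
\le\sum_{i=1}^N\cos^2(\pi t_i(\chi))+4B\]
for every $\chi$.

Because $\La$ is reduced, $e_i$ does not belong to $\La=\La^{**}$. Hence
$\chi\mapsto e^{2\pi\sqrt{-1}\,\chi\cdot e_i}$ is a non-trivial character of
$\La^*/M$, and its mean value is zero. The mean value of
$\cos^2(\pi t_i)=\frac12+\frac12\cos(2\pi t_i)$ is therefore $\frac12$.
Averaging the above inequality over $\chi$ gives
\[4(n-8\del)\le\frac N2+4B\le2n+4B.\]
Thus $n\le16\,\del+2B=1536\,\del^2+80\,\del$.\qed

\section{Intersection forms}
\label{sec:forms}

We will use the following two inequalities, in which $W$ is a $4$--manifold
with $b^+(W)=0$ and boundary $Y$, and $\s$ is a $\spc$ structure on $W$ with
restriction $\ft$ to $Y$. If $Y$ is a rational homology sphere then by
Fr\o yshov \cite[Section~2.3]{Fr10},
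\begin{equation}\label{eqn:froyshov}
\frac18\big(b_2(W)+c_1(\s)^2\big)\le-h(Y,\ft).
\end{equation}
If $Y$ is arbitrary and $c_1(\ft)$ is torsion then by Behrens and Golla
\cite[Theorem~1.1]{Behrens-Golla},
\begin{equation}\label{eqn:bg}
b^-(W)+c_1(\s)^2\le4\,\underline d(Y,\ft)+2\,b_1(Y).
\end{equation}
Here $\underline d(Y,\ft)$ is their twisted correction term, a rational number
which depends only on $Y$ and $\ft$.

The next lemma is well known. Homology and cohomology will have integer
coefficients.

\begin{lemma}\label{lemma:top}
Let $W$ be a $4$--manifold with $b^+(W)=0$ and boundary $Y$. Then the following
hold:
\begin{description}
\item[(i)]For every $\xi\in\Char(L_W)$ there is a $\spc$ structure $\s$ on $W$
such that $c_1(\s)$ restricts to a torsion class on $Y$ and
$c_1(\s)^2=-\xi^2$.
\item[(ii)]$\det L_W\le|\Tors H^2(Y)|$.
\end{description}
\end{lemma}

\proof The evaluation map $\ev:H^2(W)\to\text{Hom}(H_2(W),\z)$ is surjective.
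We identify $L_W^*$ with the group of those homomorphisms $H_2(W)\to\z$ which
vanish on the radical, and set $A:=\ev^{-1}(L_W^*)$. The image of $H_2(Y)$ is
contained in the radical, so every element of $A$ restricts to a torsion class
on $Y$.

(i) Choose any $\spc$ structure $\s_0$ on $W$. Both $\xi$ and $c_1(\s_0)$
evaluate on a class $x\in H_2(W)$ to the self-intersection of $x$ modulo $2$.
Hence $\xi=\ev(c_1(\s_0)+2y)$ for some $y\in H^2(W)$. Let $\s$ be the result of
twisting $\s_0$ by $y$. Then $c_1(\s)$ lies in $A$ and maps to $\xi$. Its
square is $-\xi^2$, because the form on $L_W$ is the negative of the
intersection form.

(ii) Let $A_0\subset A$ be the image of $H^2(W,Y)\cong H_2(W)$. Then $\ev$ maps
$A$ onto $L_W^*$ and $A_0$ onto $L_W$, whereas restriction to $Y$ embeds
$A/A_0$ in $\Tors H^2(Y)$. Thus $L_W^*/L_W$ is a quotient of a subgroup of
$\Tors H^2(Y)$.\qed

{\em Proof of Theorem~\ref{thm:rank}:} Apply Lemma~\ref{lemma:top}~(i) to a
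shortest element of $\Char(L_W)$. By \eqref{eqn:froyshov},
\[0\le\del(\hat L_W)=\del(L_W)\le H.\]
Part (ii) now follows from Theorem~\ref{thm:lattice}~(ii). If $Y$ is an
integral homology sphere then $H=-h(Y)$, and $L_W$ is unimodular by
Lemma~\ref{lemma:top}~(ii). Hence part (i) follows from
Theorem~\ref{thm:lattice}~(i).\qed

{\em Proof of Theorem~\ref{thm:finite}:} There are only finitely many $\spc$
structures $\ft$ on $Y$ with $c_1(\ft)$ torsion. By \eqref{eqn:bg} and
Lemma~\ref{lemma:top}~(i), the number $\del(\hat L_W)=\del(L_W)$ is therefore
bounded above by a constant depending only on $Y$. By
Theorem~\ref{thm:lattice}~(ii) the same is true of the rank of $\hat L_W$, and
by Lemma~\ref{lemma:top}~(ii) it is true of $\det\hat L_W=\det L_W$. Up to
isomorphism there are only finitely many lattices of given rank and determinant
\cite[Chapter~9]{Cassels}.\qed

{\em Proof of Corollary~\ref{cor:homeo}:} A smooth, simply connected
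$4$--manifold bounded by the integral homology sphere $Y$ is determined up to
homeomorphism by its intersection form \cite{Freedman,Boyer}. For each of the
finitely many reduced lattices that arise from such manifolds with negative
definite form, choose one manifold realizing it with $b_2$ as small as
possible. Any other manifold with the same reduced lattice has the same
intersection form as a blow-up of the chosen one.\qed

{\em Proof of Corollary~\ref{cor:genus}:} Let $W$ be the complement of an open
tubular neighbourhood of $\Sigma$. Its boundary is a circle bundle which depends
only on $g$ and $k$. Set $Q=H_2(X)/\text{torsion}$, and let $\sigma\in Q$ be
the class of $\Sigma$. By the exact sequence of the pair $(X,W)$, the image of
$H_2(W)$ in $Q$ is the orthogonal complement $\sigma^\perp$. This is negative
definite, since $b^+(X)=1$ and $\sigma^2>0$. Hence $b^+(W)=0$, and $L_W$ is
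$\sigma^\perp$ with the sign of the form reversed.

The vectors of square $-1$ in $\sigma^\perp$ span an orthogonal summand of $Q$.
Its complement $Q'$ contains $Q'':=\z\sigma\oplus(-\hat L_W)$ with finite
index. By Theorem~\ref{thm:finite} there are only finitely many possibilities
for the pair $(Q'',\sigma)$. For each of them there are only finitely many
possibilities for $Q'$, because $Q'$ lies between $Q''$ and its dual.\qed

\end{document}
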